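# Finite length of p-adic Banach representations with an infinitesimal character

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be the group of points of a connected reductive group over a $p$-adic field, for any prime $p$. Let $\Pi$ be an admissible Banach representation of $G$ whose locally analytic vectors have an infinitesimal character. We prove that $\Pi$ and its locally analytic vectors have finite length, and that the Gelfand–Kirillov dimension of $\Pi$ is half the dimension of a nilpotent orbit. The proof uses nilpotent Higgs fields on the Fargues–Fontaine curve.

## 1. Introduction

Let $F$ and $E$ be finite extensions of $\mathbf Q_p$, let $\mathbf G$ be a connected reductive group over $F$, and put $G=\mathbf G(F)$. Let $\Pi$ be an admissible Banach $E$-representation of $G$ whose space $\Pi^{\rm an}$ of locally $\mathbf Q_p$-analytic vectors has an infinitesimal character.

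Dospinescu, Paškūnas and Schraen asked whether $\Pi$ has finite length [DPS1, Introduction]. They also asked whether its Gelfand–Kirillov dimension is at most $d$, the dimension of the flag variety of $\mathrm{Res}_{F/\mathbf Q_p}\mathbf G$ [DPS2, Rem. 6.2]. The best previous results known to us are these.

- For general $\mathbf G$ with $d>0$, the dimension is less than $2d$ [DPS2].
- For $\mathrm{GL}_2(F)$ and its quaternionic inner form, with $p>2$, Sorgdrager [Sor] proved the bound $d$. Zhao [Zha] proved equality when $\Pi$ is infinite-dimensional.
- For the same two groups, with $p>2$ or $F=\mathbf Q_p$, Ding [Din] proved that $\Pi$ and $\Pi^{\rm an}$ have finite length. This extended cases over $\mathbf Q_p$ in [DPS2]. A mod $p$ analogue for $\mathrm{GL}_2(F)$, $p>2$, is in [DLLM].

We answer both questions for all $\mathbf G$, $F$ and $p$.

**Theorem A.** *The admissible locally analytic representation $\Pi^{\rm an}$ has finite length, and so does the admissible Banach representation $\Pi$.*

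**Theorem B.** *If $\Pi\ne0$, there is a nilpotent orbit $\mathbb O\subset \mathrm{Lie}(\mathbf G)_{\overline F}$ with*
$$\operatorname{GKdim}\Pi=\tfrac12[F:\mathbf Q_p]\dim\mathbb O .$$
*In particular $\operatorname{GKdim}\Pi\le d$. This also holds if $\Pi$ is only a representation of a compact open subgroup.*

**Method.** Small open subgroups of $G$ are nearly commutative. Their approximate characters, after rescaling, converge to Higgs fields on the Fargues–Fontaine curve. We show that the Higgs fields coming from $\Pi$ are nilpotent (§4). Suitable ones can then be moved towards zero by a Hitchin flow without leaving the support (§5). It follows that every subquotient of $\Pi^{\rm an}$ is visible at one fixed radius of analyticity. At a fixed radius, finite length follows from holonomicity (§6).

The separation into a fixed-radius statement and a uniformity statement follows [DPS2, Din]. Proposition 4.4 refines Sorgdrager's idea of transporting Casimir relations to characteristic $p$. Proposition 3.1 is modelled on the theorem of Laumon, Faltings and Ginzburg that the global nilpotent cone is Lagrangian [Gin]. Lemmas 2.1 and 2.3 are variants of the Quillen lemma and the Bernstein inequality of Ardakov–Wadsley [AW]. Higgs bundles on the Fargues–Fontaine curve are also studied in [Fon].

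**Reductions and notation.** By restriction of scalars, take $F=\mathbf Q_p$. By [Sor, Cor. 5.2], the dual of $\Pi$ embeds in its completion at some fixed radius. There, small central elements act by the exponential of the infinitesimal character. So an open subgroup of the centre acts on $\Pi$ by a character. As in [Din, Lem. 2.3], the pullback of $\Pi$ to the simply connected cover of the derived group is then admissible, with the same analytic vectors.

We therefore assume that $\mathbf G$ is semisimple and simply connected over $\mathbf Q_p$, and we regard $\Pi$ as a $\mathbf Q_p$-Banach space. Put $\mathfrak g=\operatorname{Lie}G$ and $N=\dim\mathfrak g$, and identify $\mathfrak g$ with $\mathfrak g^*$. For a point $\xi$ of $\mathfrak g$, let $d(\xi)=\frac12\operatorname{rank}\operatorname{ad}\xi$ be half the dimension of its orbit.

Fix a small lattice $\mathfrak h\subset\mathfrak g$ with $[\mathfrak h,\mathfrak h]\subset p^2\mathfrak h$ and basis $e_1,\dots,e_N$. Put $H_l=\exp(p^l\mathfrak h)$, and let $D(H_l)$ be its distribution algebra. Let $M=\Pi'$ and $M^{\rm an}=(\Pi^{\rm an})'=D(H_l)\otimes_{\mathbf Q_p[[H_l]]}M$. By [ST, Thms. 6.3 and 7.1], Theorem A follows if the lengths of chains of $G$-stable coadmissible submodules of $M^{\rm an}$ are bounded.

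Topological statements refer to Berkovich spaces. For an extension of valued fields, $\operatorname{ab}(L/C)$ is the residual transcendence degree plus the rational rank of $|L^\times|/|C^\times|$. It is additive in towers, is at most the transcendence degree, and is unchanged by completion.

## 2. Deformed Tate algebras

Call a complete discretely valued field $K$ *large* if its residue field $k$ is uncountable and algebraically closed of characteristic $p$. In this section $K$ is large, possibly of characteristic $p$, with uniformizer $\pi$. We replace $K$ by finite extensions without comment.

A *deformed Tate algebra* in $x_1,\dots,x_N$ is a Banach $K$-algebra $A$ in which the ordered monomials form an orthonormal basis and $\|[x_i,x_j]\|<1$. Its unit ball $A^\circ$ reduces to $k[x]$. Modules over $A$ are finitely generated. We write $\overline{\mathcal M}$ for the reduction of a finitely generated $A^\circ$-lattice $\mathcal M^\circ$ in $\mathcal M$, and put $\dim\mathcal M=\dim\overline{\mathcal M}$.

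We use these standard facts about filtered rings ([LvO], [AW, §3], [ST, §1]).

- $A$ is Noetherian and Auslander regular. The grade of $\mathcal M$ is $N-\dim\mathcal M$, and $\dim\operatorname{Ext}^i(\mathcal M,A)\le N-i$.
- The support and generic multiplicities of $\overline{\mathcal M}$ do not depend on the lattice.
- A homomorphism with flat reduction is flat.
- If central elements of $A^\circ$ form a regular sequence on $\overline{\mathcal M}$ with nonzero quotient, then the quotient of $\mathcal M$ by them is nonzero.

If some of the variables, say $w=(w_1,\dots,w_b)$, are central, put
$$\operatorname{Sp}\mathcal M=\{a\in\overline K^{\,b}:\ \mathcal M_{K(a)}/(w-a)\neq0\}.$$

**Lemma 2.1.**

(a) *Passing to a subquotient does not enlarge $\operatorname{Sp}$.*

(b) *If $\mathcal M\neq0$, then $\operatorname{Sp}\mathcal M\ne\emptyset$.*

(c) *If $f\in K^\circ[w]$ satisfies $|f|<1$ on $\operatorname{Sp}\mathcal M$, then $f$ is nilpotent on $\overline{\mathcal M}$.*

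*Proof.* (a) Ideals generated by central elements have the Artin–Rees property.

(b) We may assume that $\mathcal M$ is simple. It suffices to show that the centre $\Lambda$ of $\operatorname{End}_A\mathcal M$ is finite over $K$. It is a field and a Banach algebra. It has countable type, since evaluation at a generator embeds it in $\mathcal M$. Let $Z$ be its Berkovich spectrum. For $z\in Z$, the residue field of $\mathcal H(z)$ has countable dimension over $k$, so it equals $k$.

Given $f\in\Lambda$, compactness therefore gives a unit $c\in K^\circ$ with $|f+c|=\max(|f|,1)$ on $Z$: near each point, at most one residue class of $c$ fails. Hence the group $\Gamma$ of functions $\log_{|\pi|}|f|$ on $Z$, for $f\in\Lambda^\times$, is closed under min and max.

Fix a generic point of the support of $\overline{\mathcal M}$. Length at this point extends additively to $\pi$-power torsion subquotients of lattices, and so defines an index of lattices. Then $v(f)=[\mathcal M^\circ:f\mathcal M^\circ]$ is a homomorphism $\Lambda^\times\to\mathbf Z$, with $v(\pi)>0$ and $v(f)\ge v(\pi)\log_{|\pi|}\|f\|$. By the spectral radius formula, $v$ induces an order-preserving map $\Gamma\to\mathbf Z$. So it is integration against a positive measure on $Z$.

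Choose $\gamma\ge0$ in $\Gamma$ with least positive integral, and $z$ in the support of the measure with $\gamma(z)>0$. If some $\gamma'\in\Gamma$ had $0<\gamma'(z)<\gamma(z)$, then $\min(\gamma,\max(\gamma',0))$ would have a smaller positive integral. Thus $\mathcal H(z)$ is discretely valued with residue field $k$. It is therefore finite over $K$, and it contains $\Lambda$.

(c) Suppose not, and adjoin a central variable $y$. Then $yf-1$ is injective on $\overline{\mathcal M}[y]$ with nonzero cokernel, so $\mathcal M\langle y\rangle/(yf-1)\neq0$. Part (b) gives a point of $\operatorname{Sp}\mathcal M$ with $|f|=1$. ∎

Let $\delta=(\delta_i)$ satisfy $|\delta_i|\le1$ and $\max\|[x_i,x_j]\|<\min|\delta_i|^2$. Usually all the $\delta_i$ are equal. Adjoin central variables $u_i$ and put $y_i=(x_i-u_i)/\delta_i$. Each $[y_i,y_j]$ is an element of $A$ of norm less than one. So $A[u]$ completes to a deformed Tate algebra $A^\delta$ in $u,y$, which is flat over $A$.

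Its fibre at $u=a$ is a deformed Tate algebra $A(a,\delta)$ in the variables $(x_i-a_i)/\delta_i$. For an $A$-module $\mathcal N$, put $\mathcal N^\delta=A^\delta\otimes_A\mathcal N$ and $\mathcal N(a,\delta)=A(a,\delta)\otimes_A\mathcal N$. Call $a$ a *$\delta$-point* of $\mathcal N$ if $\mathcal N(a,\delta)\ne0$. This depends only on the polydisc of radius $|\delta|$ about $a$. By Lemma 2.1(b), every nonzero module has a $\delta$-point.

**Lemma 2.2.**

(a) *$A(a,\delta)$ is flat over $A$, and $\dim\mathcal N(a,\delta)\le\dim\mathcal N$.*

(b) *Suppose that $A$ and $\mathcal N$ are defined over a large subfield $K_0$, and that $x_1,\dots,x_s$ are algebraically independent on the support of $\overline{\mathcal N}$. Let $\tau_1,\dots,\tau_s\in K^\circ$ have reductions algebraically independent over the residue field of $K_0$. If all $|\delta_i|<1$, then $\mathcal N$ has a $\delta$-point $a$ with $a_i=\tau_i$ for $i\le s$.*

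*Proof.* (a) By the Koszul resolution, it suffices to show that $u_i-a_i$ is injective on $\mathcal N^\delta/(u_j-a_j)_{j<i}$ for every $\mathcal N$. For $c\in K^\circ$, the substitution $u_i\mapsto u_i+c\delta_i$ is an automorphism of $A^\delta$ fixing $A$. So if $a_i$ is an eigenvalue of $u_i$ on this quotient, then so is every $a_i+c\delta_i$. But a central element has only finitely many eigenvalues on a Noetherian module. The dimension inequality follows because flat base change does not decrease the grade.

(b) The elements $u_i-\tau_i$, $i\le s$, form a regular sequence on $\overline{\mathcal N^\delta}=\overline{\mathcal N}[y]$ with nonzero quotient. Apply Lemma 2.1(b) to the corresponding quotient of $\mathcal N^\delta$. ∎

**Lemma 2.3 (Bernstein inequality).** *Let $K$ have characteristic zero and let $\kappa>0$. There is $\epsilon=\epsilon(p,\kappa)>0$ with the following property. Let $A$ be a deformed Tate algebra in $y_1,\dots,y_N$ with*
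$$[y_i,y_j]=\hbar(\omega_{ij}+\ell_{ij}),\qquad 0<|\hbar|\le\epsilon .$$
*Assume that the $\ell_{ij}$ are affine-linear in $y$, of norm at most $\epsilon$. Assume that $\omega$ is an alternating matrix over $K^\circ$ with a $2s\times2s$ minor of absolute value at least $\kappa$. Then every nonzero left or right $A$-module has dimension at least $s$.*

*Proof.* By symmetry, suppose that $\mathcal N\neq0$ is a left module with $\dim\mathcal N<s$. Put $\omega$ in block normal form. Its first $s$ blocks have entries $\pm\kappa_i$ with $|\kappa_i|\ge\kappa$. Localize by the factor $\kappa_i$ in one variable of each of these blocks, at a point of $\mathcal N$. By Lemma 2.2, we may now assume that $\bar\omega$ has rank at least $2s$ and that $\epsilon\le|p|^{20}$.

Let $V$ be the $k$-span of the $\bar y_i$. Choose an isotropic subspace $I\subset V$ of dimension $s$ meeting the radical trivially. The connected group $\operatorname{Aut}(V,\bar\omega)$ has at most two orbits on $\mathbf P(V^*)$, and $\mathbf P(I^\perp)$ has codimension $s$ in each. So a general translate of $\mathbf P(I^\perp)$ misses the points at infinity of the support of $\overline{\mathcal N}$. After a linear change of variables, $\overline{\mathcal N}$ is therefore finite over $k[y_1,\dots,y_s]$, and $\omega$ is the standard symplectic form on $y_1,\dots,y_{2s}$.

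We now correct these $2s$ variables so that they satisfy the Weyl relations exactly. Put $Y_i=p^2y_i$ and $\hbar'=p^4\hbar$. Let $P\subset A^\circ$ be the completed $K^\circ$-span of the coefficients of the formal series $\exp(a\cdot Y)$ in $a=(a_1,\dots,a_N)$. The Campbell–Hausdorff formula gives
$$e^{a\cdot Y}e^{b\cdot Y}=\exp\Big((a+b)\cdot Y+\tfrac{\hbar'}2\omega(a,b)+\hbar'p^5\big(r_0+\textstyle\sum r_iY_i\big)\Big),\qquad r_i\in K^\circ[[a,b]].$$
Hence $P$ is a ring, closed under $\{\,,\}=[\,,]/\hbar'$. Moreover $P/\pi$ is the divided power algebra on the $Y_i$, with constant Poisson bracket $\bar\omega$.

Suppose that $Y_i'\equiv Y_i \bmod p^3P$, for $i\le2s$, satisfy $\{Y_i',Y_j'\}=\omega_{ij}+\lambda\beta_{ij}$ with $\lambda\in p^3K^\circ$ and $\beta_{ij}\in P$. This holds for $Y'=Y$. The operators $\partial_i=\{Y_i,-\}$ on $P/\pi$ are linearly independent constant derivations. The Jacobi identity says that $\bar\beta$ is a 2-cocycle in their Koszul complex. By the divided power Poincaré lemma, $\bar\beta_{ij}=\partial_i\bar\gamma_j-\partial_j\bar\gamma_i$. Replacing $Y'_i$ by $Y_i'-\lambda\gamma_i$ replaces $\lambda$ by $\pi\lambda$. In the limit, dividing by $p^2$ gives $y_i'\equiv y_i\bmod\pi$ with $[y_i',y_j']=\hbar\omega_{ij}$ for $i,j\le 2s$.

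Now $\mathcal N^\circ$ is finite over the commutative ring $K^\circ\langle y_1',\dots,y_s'\rangle$. The annihilator of $\mathcal N$ in $K\langle y_1',\dots,y_s'\rangle$ is a proper ideal stable under all partial derivatives, so it is zero. Hence $\dim\overline{\mathcal N}=s$, a contradiction. ∎

The next lemma says that the intersection of a support with a moving slice cannot disappear unless it reaches the boundary of the slice. Write $\mathbf B^b$ for the closed unit polydisc.

**Lemma 2.4 (continuity principle).** *Let $\mathcal N$ be a module over a deformed Tate algebra $A$ in $N$ variables, and let $\delta$ be as above. Let $\mathcal T$ be a smooth $K$-affinoid of pure dimension $N-s+1$, with maps $\Psi:\mathcal T\to\mathbf B^N$ and $f:\mathcal T\to\mathbf B^1$. Let $\Sigma$ be the set of $x\in\mathcal T(\overline K)$ for which $\Psi(x)$ is a $\delta$-point of $\mathcal N$. Assume:*

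(i) *for $x\in\Sigma$, all nonzero left and right $A(\Psi(x),\delta)$-modules have dimension at least $s$;*

(ii) *$\Sigma$ lies in a compact subset of the relative interior $\operatorname{Int}(\mathcal T/\mathbf B^1)$.*

*If $\Sigma\ne\emptyset$, then $f$ vanishes at some point of $\Sigma$.*

*Proof.* Embed $\mathcal T$ as a closed subspace of $\mathbf B^b$, with coordinates $w=(u,w')$ such that $u=\Psi$ and $f$ is one of the $w'$. The algebra $\mathcal A=A^\delta\langle w'\rangle$ has $b+N$ variables and is flat over $A$. Take a projective resolution $P_\bullet$ of $\mathcal O(\mathcal T)$ over $K\langle w\rangle$, of length $b-N+s-1$. Consider the perfect complex
$$\mathcal K=P_\bullet\otimes_{K\langle w\rangle}(\mathcal A\otimes_A\mathcal N).$$
By Lemma 2.1(a), its homology modules have $\operatorname{Sp}\subset\Sigma$. Also $H_0(\mathcal K)\ne0$.

The cohomology of $R\!\operatorname{Hom}(\mathcal K,\mathcal A)$ is built from that of the complexes $P_\bullet^\vee\otimes(\operatorname{Ext}^i_A(\mathcal N,A)\otimes_A\mathcal A)$. Let $i>N-s$. By flatness, the localization of $\operatorname{Ext}^i_A(\mathcal N,A)$ at $\Psi(x)$ has dimension less than $s$, and it vanishes for $x\notin\Sigma$. By (i) it vanishes for all $x$. By Lemma 2.1 the corresponding complex is acyclic. So $R\!\operatorname{Hom}(\mathcal K,\mathcal A)$ lies in degrees at most $b-1$.

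If every homology module of $\mathcal K$ had grade at least $b$, this dual complex would also lie in degrees at least $b$, and so would vanish. Hence some homology module $\mathcal M$ has dimension at least $N+1$.

By (ii) and the definition of the relative interior [Ber, 2.5.2], for each $w_i$ there is a monic polynomial $q_i$ over $K^\circ[f]$ with $|q_i(w_i)|<1$ on $\Sigma$. By Lemma 2.1(c), $\overline{\mathcal M}$ is finite over $k[f,y_1,\dots,y_N]$. Its dimension shows that it has positive rank. Therefore
$$\operatorname{rank}_{k[y]}\overline{\mathcal M}/f>\operatorname{rank}_{k[y]}\overline{\mathcal M}[f].$$

Suppose $f\mathcal M=\mathcal M$. Then $f$ is bijective on $\mathcal M$, and $\mathcal C=\mathcal M^\circ/f\mathcal M^\circ$ is killed by a power of $\pi$. The two displayed modules are $\mathcal C/\pi$ and $\mathcal C[\pi]$, whose ranks are equal by additivity. This is a contradiction. So $\mathcal M/f\ne0$, and Lemma 2.1(b) gives the required point. ∎

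## 3. Nilpotent Higgs fields

Let $C/\mathbf Q_p$ be complete and algebraically closed. Let $X$ be the Fargues–Fontaine curve of $C^\flat$, with its point $\infty$. Put $\varpi=p^\flat$ and $B_k=H^0(X,\mathcal O(k))$. We give $B_k$ the Gauss norm $\|\cdot\|$ for which $\|[\varpi]\|=|p|$. Let $\theta:B_k\to C$ be evaluation at $\infty$, and let $t=\log[\varepsilon]\in B_1$. We use the following known facts.

- Vector bundles on $X$ are classified by their slopes. One has $B_1=\varprojlim_{x\mapsto x^p}(1+\mathfrak m_C)$, and $\theta$ identifies $B_1/\mathbf Q_pt$ with $C$ [FF].
- A map of coherent sheaves on $X$ induces on $H^0$ a map of Banach spaces with closed image [Col].
- As $\mathbf G$ is simply connected, a $\mathbf G$-bundle on $X$ with semistable adjoint bundle is trivial. In a family of $\mathbf G$-bundles the geometrically trivial locus is open, and the trivializations form a pro-étale $G$-torsor over it [FS, III.2 and III.4].

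Put $\mathfrak A(C)=\mathfrak g\otimes B_1$. An element $\phi$ is an $\mathcal O(1)$-valued Higgs field on the trivial bundle. Equivalently, it is a continuous character $\mathfrak g\to1+\mathfrak m_C$. Write
$$\phi_m=(\phi(p^{-m}e_i))_i,\qquad\text{so that}\qquad \phi_{m+1}^p=\phi_m,\quad \theta\phi=p^m\log\phi_m .$$
Thus $\mathfrak A$ is an inverse limit of open polydiscs. It is perfectoid, and tilting identifies its underlying space with the open polydisc about $1$ over $C^\flat$. The compact sets $U_m=\{|\phi_m-1|\le|p|\}=p^mU_0$ are commensurable with norm balls, uniformly in $C$.

Call $\phi$ *nilpotent* if $P(\phi)=0$ in $B_{\deg P}$ for every homogeneous invariant polynomial $P$ of positive degree.

### A dimension bound

**Proposition 3.1.** *Let $C_0\subset C$ be a complete algebraically closed subfield, and let $\phi\in\mathfrak A(C)$ be nilpotent. Then $\phi\in\mathfrak A(C_1)$, where $C_1$ is the completed algebraic closure of a field generated over $C_0$ by at most $d(\theta\phi)$ coordinates of $\theta\phi$.*

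*Proof.* **The tangent bundle.** The element $\phi/t$ is nilpotent over the function field of $X$. Since $\mathbf Q_p$ is algebraically closed in that field, its geometric orbit $\mathbb O$ is defined over $\mathbf Q_p$.

Let $\mu:\widetilde{\mathbb O}\to\overline{\mathbb O}$ be the Jacobson–Morozov resolution. It is the closure of the graph of the map sending an element of $\mathbb O$ to its canonical parabolic, and geometrically it is $\mathbf G\times^{\mathbf P}\mathfrak g_{\ge2}$. It is a smooth closed subvariety of $T^*\mathcal P\subset\mathcal P\times\mathfrak g$, where $\mathcal P\subset\mathbf P^b$ is a variety of parabolics over $\mathbf Q_p$. The restriction $\omega$ of the symplectic form has weight one under scaling, and is nondegenerate over $\mathbb O$.

The parabolic of $\phi/t$ extends to a map $X\to\mathcal P$, given by some $v\in B_k^{b+1}$. The pair $\sigma=(v,\phi)$ defines a section of the twist of $\widetilde{\mathbb O}$ by $\mathcal O(1)$. Let $\mathcal V$ be the pullback of the vertical tangent bundle. There are maps
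$$\mathfrak g\otimes\mathcal O\to\mathcal V,\qquad d\mu:\mathcal V\to\mathfrak g\otimes\mathcal O(1),\qquad \omega:\mathcal V\to\mathcal V^\vee(1).$$
Generically they are surjective, injective and bijective, respectively.

**The condition at $\infty$.** Let $\mathbb O'$ be the orbit of $\theta\phi$. Choose a smooth $\mathbf G$-stable locally closed subvariety $S\subset\mu^{-1}(\mathbb O')$, defined over $\overline{\mathbf Q}_p$, that contains $\sigma(\infty)$.

The fibres of $S\to\mathbb O'$ are smooth. They are isotropic, because $T^*\mathcal P\times_{\mathfrak g}T^*\mathcal P$ is a finite union of conormal bundles and subvarieties of isotropic varieties are isotropic [CG, §§1.3, 3.3]. They are orthogonal to the $\mathbf G$-orbits, because $\mu$ is a moment map. Hence $\omega|_S$ has rank at most $\dim\mathbb O'$.

Let $\mathcal V'\subset\mathcal V$ consist of the sections tangent to $S$ at $\infty$. It contains the image of $\mathfrak g\otimes\mathcal O$, so its slopes are nonnegative. The cokernel of $\omega:\mathcal V'\to\mathcal V'^\vee(1)$ has length $\operatorname{rk}\mathcal V'-2\deg\mathcal V'$. Its length at $\infty$ is at least $\operatorname{rk}\mathcal V'-\dim\mathbb O'$. Thus $\deg\mathcal V'\le d(\theta\phi)$.

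If $\deg\mathcal V'>0$, the positive-slope part of $\mathcal V'$ has no nonzero map to $\mathfrak g\otimes\mathcal O$. So some coordinate $\ell$ of $d\mu$ is nonzero on that part at $\infty$. Imposing $\ell=0$ at $\infty$ lowers the degree by one and keeps the slopes nonnegative. After using at most $d(\theta\phi)$ coordinates $\ell_i$, we reach a trivial bundle $\mathcal V''$. Define $C_1$ using the elements $\ell_i(\theta\phi)$.

**Rigidity.** Consider the following finite system of equations for $\sigma'=(v',\phi')$:

- the equations of the cone over $\widetilde{\mathbb O}$;
- the equations of the cone over $\overline S$, applied to $\theta\sigma'$;
- $\ell_i(\theta\phi')=\ell_i(\theta\phi)$.

Work over any complete algebraically closed $C'\supset C$. The differential $J$ of the system at $\sigma$ comes from a map of coherent sheaves whose kernel is an extension of $\mathcal V''$ by $\mathcal O$. So $J$ has closed image, and its kernel is finite-dimensional over $\mathbf Q_p$.

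If $\sigma+h$ is a solution, then $\|Jh\|=O(\|h\|^2)$. Hence $h$ is within $O(\|h\|^2)$ of $\ker J$. It follows that the sufficiently small values of $\|h\|$ form a countable set.

Since $C_1$ is algebraically closed, the norm on $C\widehat\otimes_{C_1}C$ is multiplicative [Poi, Cor. 3.14]. So the spectrum of this algebra is connected. Embed all its residue fields, over the first copy of $C$, in one field $C'$. Each point then gives a solution $\sigma+h$, namely the image of $\sigma$ under the second copy of $C$. The function $\|h\|$ is continuous on the spectrum and vanishes at the diagonal. By connectedness and countability it vanishes identically. Thus every coordinate $c$ of every $\phi_m$ satisfies $c\otimes1=1\otimes c$, and so lies in $C_1$. ∎

### A Hitchin flow

Fix $R_0>0$. Let $S$ be affinoid perfectoid over $C$, let $z\in\mathcal O(S)$ satisfy $|z|\le R_0$, and let $\phi\in\mathfrak A(S)$. Lift $z$ to $\tilde z\in p^{-b}A_{\inf}(S)$, with $b$ depending only on $R_0$. Consider the tube $|p-[\varpi]|\le|p|^2$ around $\infty$ in $X_S$.

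Suppose that the coefficients of the characteristic polynomial of $\phi$ in a faithful representation are sufficiently small. By Cayley–Hamilton, $\exp(\tilde z\phi/t)$ then converges on the boundary $|p-[\varpi]|=|p|^2$ of the tube. Use it to glue the trivial $\mathbf G$-bundles inside and outside the tube. Changing $\tilde z$ changes the gluing by an exponential that is regular on the tube. So we obtain a canonical $\mathbf G$-bundle $\mathcal E_{z,\phi}$. As $\phi$ commutes with the gluing, it is a Higgs field on $\mathcal E_{z,\phi}$.

Let $\mathcal D\subset\{|z|<R_0\}\times\mathfrak A$ be the open set where this bundle is defined and geometrically trivial. Let $\widetilde{\mathcal D}\to\mathcal D$ be the $G$-torsor of trivializations. Expressing the Higgs field in a trivialization gives a $G$-equivariant map
$$\Phi:\widetilde{\mathcal D}\to\mathfrak A .$$
At points over $(z,\phi)$ we have, by construction:

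**(3.2)** *$\Phi$ and $\phi$ have the same invariant polynomials, and $\theta\Phi$ is conjugate to $\theta\phi$.*

Over $z=0$ there is a canonical trivialization, for which $\Phi=\phi$.

Let $\eta_r\in\mathbf A^1_C$ be the Gauss point of the disc $|z|\le r$. Below, $R_0$ is always taken larger than the radii in use.

**Proposition 3.3.** *Let $\phi\in\mathfrak A(C)$ be nilpotent.*

(a) *For every $r\ge0$, the point $(\eta_r,\phi)$ lies in $\mathcal D$.*

(b) *Let $\Phi_r$ be the value of $\Phi$ at a geometric point above it. Then $\inf_{g\in G}\|g\Phi_r\|\to0$ as $r\to\infty$.*

*Proof.* **Galois cohomology.** We use Tate's method [Tat]. Let $r>0$ and $L=\mathcal H(\eta_r)$. Let $C'$ be a completed algebraic closure of $L$, with Galois group $\mathcal G$. Let $c:\mathcal G\to\mathbf Z_p$ be the Kummer character of $z$.

The completion of $L(z^{1/p^\infty})$ is perfectoid. It is the orthogonal sum of the lines $Lz^a$, for $a\in\mathbf Z[1/p]\cap[0,1)$. A generator $\gamma$ of its Galois group acts on the lines with $a\neq0$ by nontrivial $p$-power roots of unity. Together with almost purity, this gives:

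**(3.4)** *Every continuous cocycle $f:\mathcal G\to C'$ has the form $f(\sigma)=\alpha c(\sigma)+\sigma\beta-\beta$, with $\alpha\in L$ unique and $|\alpha|,|\beta|\le p^2\sup|f|$.*

The connecting map $L\to H^1(\mathcal G,C')=Lc$ for $B_{\rm dR}^+(C')/t^2$ is a continuous $C$-linear derivation. Since $\sigma[z^\flat]\equiv[z^\flat](1+c(\sigma)t)$ modulo $t^2$, it equals $z\,d/dz$. By the Mittag-Leffler expansion, its kernel is $C$. Induction on the powers of $t$ gives
$$B_{\rm dR}(C')^{\mathcal G}=B_{\rm dR}(C).$$

**Proof of (a).** The case $r=0$ is clear. For $r>0$, the adjoint bundle of $\mathcal E_{z,\phi}$ is the modification of $\mathfrak g\otimes\mathcal O$ at $\infty$ by the lattice $\exp(\tilde z\operatorname{ad}\phi/t)(\mathfrak g\otimes B^+_{\rm dR})$. Suppose it is not semistable.

Its maximal destabilizing subbundle has positive degree. It determines a $\mathcal G$-stable subspace $\mathcal F\subset\mathfrak g\otimes B_{\rm dR}(C')$, which is therefore defined over $B_{\rm dR}(C)$.

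Choose $a\in\mathbf Q_p$ with $0<|a|<r$. The translation $z\mapsto z+a$ extends to an automorphism of $C'/C$. This carries $\mathcal E_{z,\phi}$ to $\mathcal E_{z+a,\phi}$ and fixes $\mathcal F$. The element $\exp(a\phi/t)$ is regular away from $\infty$, and it also carries $\mathcal E_{z,\phi}$ to $\mathcal E_{z+a,\phi}$. By uniqueness of the Harder–Narasimhan filtration, it preserves $\mathcal F$. Hence $\operatorname{ad}\phi$ preserves $\mathcal F$.

The modification thus acts unipotently on $\mathcal F$, and does not change the degree of the subbundle. So $\mathfrak g\otimes\mathcal O$ has a subbundle of positive degree, which is absurd.

**An estimate at $\infty$.** Galois acts on the chosen trivialization through a continuous homomorphism $\rho:\mathcal G\to G$. We claim that, for the operator norm attached to any $\rho$-invariant norm on $\mathfrak g$,
$$\|\operatorname{ad}\theta\Phi_r\|\le c_1/r,\qquad c_1=c_1(p,N).\tag{3.5}$$

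Such a norm gives a $\mathcal G$-invariant norm on the fibre of the adjoint bundle at $\infty$. In the basis of this fibre given by $\tilde z=[z^\flat]$, the Galois cocycle is $\exp(c(\sigma)\nu)$, where $\nu=z\operatorname{ad}\theta\phi$ is nilpotent with entries in $L$. We must bound the operator $\nu$.

Triangularize $\operatorname{ad}\theta\phi$ over $C$. Then make a unipotent change of basis over $C'$ and rescale by elements of $C$, to get a basis that is orthonormal up to a factor $2$. In this basis the cocycle is upper unipotent with bounded entries.

Suppose the cocycle agrees with $\exp(c\nu')$ below the $i$-th superdiagonal, where $\nu'$ is strictly upper triangular with entries in $L$. The difference on the $i$-th superdiagonal is an additive cocycle. By (3.4), bounded changes of the basis and of $\nu'$ remove it. By induction the cocycle becomes $\exp(c\nu')$, with all bounds depending only on $p$ and $N$.

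The total change of basis $T$ satisfies $\exp(c(\sigma)\nu)\,\sigma(T)=T\exp(c(\sigma)\nu')$. So $T$ is fixed by $\ker c$ and killed by a power of $\gamma-1$. Hence $T$ has entries in $L$, and $\nu T=T\nu'$. This proves (3.5).

**Proof of (b).** Suppose the infimum is bounded below along a sequence $r\to\infty$. By [Lan], there is a continuous equivariant map $y\mapsto|\cdot|_y$ from the building of $G$ to the norms on $\mathfrak g$, sending each apartment affinely into an apartment. The resulting function $y\mapsto\log\|\Phi_r\|_y$ is convex. It is $\rho(\mathcal G)$-invariant, because $\mathcal G$ acts isometrically on $B_1(C')$.

The set where $\|\Phi_r\|_y$ is at most twice its infimum is nonempty, closed, convex and invariant. So it contains a fixed point of $\rho(\mathcal G)$. Change the trivialization to move that point into a fixed compact fundamental domain. With $c_2$ independent of $r$, we then have
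$$\|\Phi_r\|\le c_2\inf_g\|g\Phi_r\|,\qquad \|\theta\Phi_r\|\le c_2/r .$$

Rescale $\Phi_r$ by a power of $p$ so that its norm lies in $[1,p]$. Its value at $\infty$ still tends to zero. So along a subsequence it equals $\ell t+o(1)$ for a fixed nonzero $\ell\in\mathfrak g$. This $\ell$ is nilpotent, by (3.2). By Jacobson–Morozov, elements of $G$ move $\ell$ arbitrarily close to zero. This contradicts the first inequality. ∎

## 4. Limit supports

### Localizing distribution algebras

Let $K$ be large, let $l\ge2$, and let $r\in K$ satisfy $|p|\le|r|<1$ and $r\ne0$. Put $g_i=\exp(p^le_i)$. Let $D_r(H_l)$ be the completion of $K\otimes\mathbf Z_p[[H_l]]$ in which the ordered monomials in the $(g_i-1)/r$ are orthonormal [ST, §4].

Commutators in $H_l$ lie in $H_{2l}=H_l^{p^l}$, and $\|h-1\|\le|r|^{l+1}$ for $h\in H_{2l}$. So $D_r(H_l)$ is a deformed Tate algebra. For $|a_i-1|\le|r|$ and $|r|^{l/2}\le|\delta|\le|r|$, it has a localization $A_l(a,\delta)$ with variables $(g_i-a_i)/\delta$. For fixed $r$ and $\delta$, this exists for all large $l$.

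In characteristic $p$, the algebra $A_l(a,\delta)$ is flat over $\mathbf F_p[[H_l]]$, by passage to graded rings and Lemma 2.2. In characteristic zero, for coadmissible $Q$ put
$$Q_l(a,\delta)=A_l(a,\delta)\otimes_{D(H_l)}Q .$$
This is exact in $Q$, by [ST, §§3–4] and Lemma 2.2. It is nonzero exactly when $Q$ has a nonzero continuous $H_l$-map to a Banach representation on which $\|g_i-a_i\|\le|\delta|$. We also allow centres $a$ over the completed algebraic closure of $K$, by approximating them.

**Lemma 4.1.** *Assume that the algebras involved are defined.*

(a) *If $|\delta|^p\ge|p|$, then $Q_{l+1}(a^p,\delta^p)=Q_l(a,\delta)$, and the two dimensions agree.*

(b) *If $|\delta|\le|p|^{N+2}$, then $Q_{l+1}(a^p,p\delta)=\bigoplus_{\zeta\in\mu_p^N}Q_l(\zeta a,\delta)$.*

*Proof.* The monomials $g^\alpha$, $0\le\alpha_i<p$, form a basis of $D(H_l)$ over $D(H_{l+1})$.

In (a), $(g_i^p-a_i^p)/\delta^p$ is a monic integral polynomial of degree $p$ in $(g_i-a_i)/\delta$. So the $g^\alpha$ also form a basis of $A_l(a,\delta)$ over $A_{l+1}(a^p,\delta^p)$, and the map on reductions is finite.

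In (b), each map $A_{l+1}(a^p,p\delta)\to A_l(\zeta a,\delta)$ is an isomorphism, as one sees on reductions. The matrix of
$$\bigoplus_\alpha A_{l+1}(a^p,p\delta)\,g^\alpha\to\prod_\zeta A_l(\zeta a,\delta)$$
is within $|\delta|$ of the matrix $((\zeta a)^\alpha)$, whose inverse has norm at most $|p|^{-N}$. So it is invertible. ∎

### Weights

Now let $K$ be large of characteristic zero, and let $C$ be its completed algebraic closure. Call $\phi\in\mathfrak A(C)$ an *$(n,m)$-weight* of $Q$ if there is a nonzero continuous $H_{n-m}$-map from $Q$ to a $C$-Banach representation on which
$$\|\exp(p^nx)-\phi(x)\|\le|p|\qquad(x\in p^{-m}\mathfrak h).$$
For fixed $m$, for $\phi$ in a compact set, and for $n$ large, this is equivalent to $Q_{n-m}(\phi_m,p)\neq0$. Indeed, the exponential is additive on $p^l\mathfrak h$ modulo $H_{2l}$.

An $(n,m+1)$-weight is an $(n,m)$-weight. If $Q$ has a compatible $G$-action, then transport of structure gives:

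**(∗)** *For each compact $\Omega\subset G$ there is $b$ such that $\Omega$ carries $(n,m+b)$-weights to $(n,m)$-weights.*

Fix a nonprincipal ultrafilter on $\mathbf N$. Limits and the phrase "almost all $j$" refer to it. Let $Q^j$ be coadmissible subquotients of $M^{\rm an}$, and let $n_j\to\infty$. Their *limit support* $Y\subset\mathfrak A_C$ is the set of points $\phi$ with the following property: for every neighbourhood $\mathcal U$ of $\phi$ and every $m$, the set $\mathcal U$ contains an $(n_j,m)$-weight of $Q^j$ for almost all $j$.

The set $Y$ is closed. It is $G$-stable if the $Q^j$ are. By exactness, it is contained in the limit support of the constant sequence $M^{\rm an}$. A finite covering argument gives:

**(∗∗)** *If a compact set misses $Y$, then for some $m$ and almost all $j$ it contains no $(n_j,m)$-weight of $Q^j$.*

**Lemma 4.2.** *Fix $m_0$. Let $a_j$ lie in a fixed closed polydisc of radius less than one about $1$. Suppose that for every $\delta$ we have $Q^j_{n_j-m_0}(a_j,\delta)\ne0$ for almost all $j$. Then there are $\phi^j\in\mathfrak A(C)$ with $\phi^j_{m_0}=a_j$ such that, for every $m$, $\phi^j$ is an $(n_j,m)$-weight of $Q^j$ for almost all $j$. Their limit lies in $Y$.*

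*Proof.* For each fixed $m$, repeated use of Lemma 4.1(b) gives such a lift for almost all $j$. For each $j$, use the largest $m\le j$ for which a lift exists. The $\phi^j$ lie in a compact set, so they have a limit. ∎

**Lemma 4.3.** *Let $\mathcal C\subset\mathfrak A_C$ be compact, with $d(\theta\phi)\ge s$ on $\mathcal C$. Take $m$ large, and then $n$ large. For $\phi\in\mathcal C(C)$, every nonzero left or right $A_{n-m}(\phi_m,p)$-module has dimension at least $s$.*

*Proof.* By Lemma 2.2 we may pass to a nonzero localization over some $A_{n-m}(a,p^2)$ with $|a-\phi_m|\le|p|$. This algebra has variables $y_i=(p^{n-m}e_i-\log a_i)/p^2$. If $c_{ij}^k$ are the structure constants of $\mathfrak h$, then
$$[y_i,y_j]=p^{n-2m-4}\sum_kc_{ij}^k\,(p^m\log a_k+p^{m+2}y_k).$$
Here $p^m\log a\equiv\theta\phi\bmod p^{m+1}$. On $\mathcal C$ the matrix $\theta\phi([e_i,e_j])$ is bounded, and the largest of its $2s\times2s$ minors is bounded below. After rescaling by a constant, Lemma 2.3 applies. ∎

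### Nilpotence

The next proposition is where we use that $M^{\rm an}$ comes from a Banach representation.

**Proposition 4.4.** *Let $Y$ be the limit support of the constant sequence $M^{\rm an}$.*

(a) *Let $P$ be a homogeneous polynomial on $\mathfrak g$ over $\mathbf Q_p$. If $P(\theta\phi)=0$ on $Y$, then $P(\phi)=0$ on $Y$.*

(b) *Every point of $Y$, and hence of every limit support, is nilpotent.*

*Proof.* We describe $Y$ in characteristic $p$. Let $M^\circ\subset M$ be a finitely generated $\mathbf Z_p[[H_0]]$-lattice. The field $C^\flat$ is the completed algebraic closure of the large field $k((\varpi))$. Write $a\in(1+\mathfrak m_{C^\flat})^N$ for the tilted coordinates of $\phi$.

Work in the interior of $U_{-b}$, for arbitrary $b\ge0$. For $m\ge0$, fix $l\ge2p^{m+b}$ and put $\delta=\varpi^{p^m}$. Take a resolution of $M^\circ$ by finite free $\mathbf Z_p[[H_l]]$-modules. Let $F_\bullet(a)$ be its tensor product with the unit ball of $A_l(a,\delta)$ over $C^\flat$. By flatness, $H_1F_\bullet(a)$ is torsion. Let $\Sigma_m$ be the set of $\phi$ for which $H_0F_\bullet(a)$ is not torsion.

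For $c\in C^\flat$ write $c_{(n)}=(c^{1/p^{n-l}})^\sharp\in C$. Define $F'_\bullet(a)$ in the same way, using $A_l(a_{(n)},\delta_{(n)})$ over $C$. By Lemma 4.1(a), for large $n$ the point $\phi$ is an $(n,m)$-weight exactly when $H_0F'_\bullet(a)$ is not torsion.

For fixed $B$ and large $n$, the map $c\mapsto c_{(n)}$ identifies $\mathcal O_{C^\flat}/\varpi^B$ with $\mathcal O_C/\varpi_{(n)}^B$. The commutation relations in both algebras come from fixed power series over $\mathbf Z_p$, by substituting $g_i=a_i+\delta y_i$ and dividing by $\delta^2$. The differentials come from fixed series by the same substitution. Hence for each $B$ and all large $n$, uniformly in $a$,
$$F_\bullet(a)/\varpi^{B+1}\cong F'_\bullet(a)/\varpi_{(n)}^{B+1}.\tag{4.5}$$

*Claim 1. Each $\phi\in\Sigma_m$ is an $(n,m)$-weight for all large $n$.*

Choose $B$ such that $\varpi^B$ kills $H_1(F_\bullet(a)/\varpi^{B+1})$. This is possible because $H_1F_\bullet(a)$ and the torsion of $H_0F_\bullet(a)$ have bounded exponent. By Nakayama's lemma, $\varpi^B$ does not kill $H_0(F_\bullet(a)/\varpi^{B+1})$. Both statements pass to $F'_\bullet$ by (4.5).

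Suppose $H_0F'_\bullet$ were torsion. For $x\in F_0'$, write $\varpi_{(n)}^ix=\partial y$ with $i\ge0$ minimal. If $i>B$, the statement about $H_1$ gives $\partial y\in\varpi_{(n)}\partial F_1'$, contradicting minimality. So $\varpi_{(n)}^B$ kills $H_0F'_\bullet$, a contradiction.

*Claim 2. If an affinoid domain $V$ of the tilted polydisc misses $\Sigma_m$, then for large $n$ it contains no $(n,m)$-weight.*

We may define $V$ over a finite extension of $k((\varpi))$. Embed it as a closed subspace of a polydisc with coordinates $(u,w')$, where $u$ are the original coordinates. Let $\mathcal N=D_r(H_l)\otimes M^\circ$ with $r=\varpi^{p^{-b}}$. Adjoin $w'$ to the family $\mathcal N^{\delta/r}$ of its localizations, and divide by the ideal of $V$. This module has empty $\operatorname{Sp}$, so it vanishes by Lemma 2.1(b).

Specializing the finitely many identities that express this vanishing, we find one $B$ such that $\varpi^B$ kills $H_0F_\bullet(a)$ for all $a\in V(C^\flat)$. By (4.5) and Nakayama's lemma, $H_0F_\bullet'(a)$ is torsion for large $n$, uniformly in $a$.

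*Proof of (a).* The claims show that $Y=\bigcap_m\overline{\Sigma_m}$ in the interior of $U_{-b}$. For $\zeta\in k^\times$, the substitution $\varpi\mapsto\zeta\varpi$ extends to an isometric automorphism of $C^\flat$. This preserves each $\Sigma_m$, because $M^\circ/p$ is defined over $\mathbf F_p$. So it preserves $Y$. These automorphisms move the point $\infty$, given by $p=[\varpi]$, to the distinct points $p=[\zeta\varpi]$. Thus for $\phi\in Y$ the section $P(\phi)$ has infinitely many zeros on the curve, and so it is zero.

*Proof of (b).* Let $P$ be invariant of degree $e>0$, with symmetrization $\widetilde P\in Z(U(\mathfrak g))$. In $A_{n-m}(\phi_m,p)$ we have $\|p^ne_i-\theta\phi(e_i)\|\le|p|^{m+1}$. So $p^{ne}\widetilde P$ is within $O(|p|^m)$ of $P(\theta\phi)$, uniformly for $\phi$ in a compact set. On $M^{\rm an}$, the element $p^{ne}\widetilde P$ acts by $p^{ne}$ times a fixed element of $E$. Letting $n$ and then $m$ grow gives $P(\theta\phi)=0$ on $Y$. Now apply (a). ∎

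### A generic slice

For a general sequence $(Q^j,n_j)$, put
$$s=\max_{m\in\mathbf Z,\ r}\ \lim_j\ \dim\big(D_r(H_{n_j-m})\otimes Q^j\big).$$
This does not depend on $K$. Assume $s\ge0$, and let the maximum be attained at $(m_0,r_0)$. After reordering the basis, the first $s$ variables are algebraically independent on the support of the reduction of $D_{r_0}(H_{n_j-m_0})\otimes Q^j$ for almost all $j$.

Choose a large field $K_0\ni r_0$, with residue field $k_0$ and completed algebraic closure $C_0$. Take $K$ to be the complete unramified extension of $K_0$ with residue field $\overline{k_0(\bar\tau_1,\dots,\bar\tau_s)}$, where the $\bar\tau_i$ are indeterminates. Let $\tau_i$ be their Teichmüller lifts. Then $C$ is the completed algebraic closure of $C_0(\tau_1,\dots,\tau_s)$. Define
$$W=\{\phi\in\mathfrak A_C:\ (\phi_{m_0})_i=1+r_0\tau_i\text{ for }i\le s\},$$
$$Z=\{\phi\in W:\ \phi\text{ is nilpotent and }d(\theta\phi)\le s\}.$$
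We have $W=\varprojlim W_m$, where the $W_m$ are smooth of dimension $N-s$ and the transition maps are finite étale.

**Proposition 4.6.**

(a) *$d(\theta\phi)\le s$ on $Y$.*

(b) *There are $\phi^j\in W(C)$ such that, for every $m$, $\phi^j$ is an $(n_j,m)$-weight of $Q^j$ for almost all $j$. Their limit lies in $Y\cap Z$.*

(c) *If $\phi\in Z$, then $d(\theta\phi)=s$, and $\mathcal H(\phi)$ has the same residue field and value group as $C$.*

*Proof.* (a) Apply Lemma 4.3 to a small compact neighbourhood of $\phi$, and use Lemma 2.2(a).

(b) Apply Lemma 2.2(b) with radii $\delta_j$ tending slowly to zero, and then Lemma 4.2. The limit lies in $Z$ by (a) and Proposition 4.4.

(c) By Proposition 3.1, a geometric point above $\phi$ is defined over a complete algebraically closed field $C_1\supset C_0$ with $\operatorname{ab}(C_1/C_0)\le d(\theta\phi)\le s$. This field contains the $\tau_i$, hence contains $C$. Since $\operatorname{ab}(C/C_0)=s$, we get $d(\theta\phi)=s$ and $\operatorname{ab}(C_1/C)=0$. As $C$ is algebraically closed, the last assertion follows. ∎

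**Proof of Theorem B.** Take $Q^j=M^{\rm an}$ and $n_j=j$. Flatness gives $s\le\operatorname{GKdim}\Pi$. By faithful flatness of the distribution algebra [ST, Thm. 5.2], $D_r(H_2)\otimes M$ has dimension $\operatorname{GKdim}\Pi$ for $|r|$ close to $1$. By Lemma 4.1(a), so does $M^{\rm an}_n(1,p)$ for large $n$. Hence $s=\operatorname{GKdim}\Pi$.

The minors of size $2s+1$ of $\operatorname{ad}\theta\phi$ vanish on $Y$. By Proposition 4.4(a), so do those of $\operatorname{ad}\phi$. Take $\phi\in Y\cap Z$. Since $d(\theta\phi)=s$, the orbit of its generic value $\phi/t$ has dimension exactly $2s$. This nilpotent orbit is defined over $\mathbf Q_p$, as noted in the proof of Proposition 3.1. Galois permutes the $[F:\mathbf Q_p]$ factors of the restriction of scalars transitively, so the components of the orbit in these factors have equal dimension. Only the action of a compact open subgroup was used. ∎

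## 5. All subquotients are visible at one radius

Put $Q_{(n)}=Q_n(1,p^2)$. If $Q_{(n)}\ne0$, then $Q_{(n+1)}\ne0$. If $Q\neq0$, then $Q_{(n)}\ne0$ for large $n$, because $Q$ maps nontrivially to some $D_r(H_2)\otimes Q$.

**Theorem 5.1.** *There is $n_0$ such that $Q_{(n_0)}\ne0$ for every nonzero $G$-stable coadmissible subquotient $Q$ of $M^{\rm an}$.*

*Proof.* Otherwise there are such subquotients $Q^j$ and integers $n_j\to\infty$ with $Q^j_{(n_j)}=0$ and $Q^j_{(n_j+1)}\ne0$. Then $s\ge0$. Take $K,Y,W,Z$ and $\phi=\lim\phi^j$ as in Proposition 4.6.

An $(n_j,1)$-weight in $U_1$ would force $Q^j_{(n_j)}\neq0$. So the closed $G$-stable set $Y$ misses $U_2$.

By Proposition 4.6(c), there is a unique point of $\mathbf A^1_C\times W$ over $(\eta_r,\phi)$, and we denote it in the same way. Apply Proposition 3.3 over the completed algebraic closure of $\mathcal H(\phi)$. By part (a), this point lies in $\mathcal D$. We shall show that, for every $R$,
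$$\Phi\text{ maps the fibre over }(\eta_R,\phi)\text{ into }Y.\tag{5.2}$$
For large $R$ this contradicts Proposition 3.3(b).

**Step 1: charts along the path.** At a point of $\mathcal D$, the monodromy of $\widetilde{\mathcal D}$ lies in a compact open subgroup $J\subset G$. The étale, partially proper map $\widetilde{\mathcal D}/J\to\mathcal D$ has a section at that point, and hence on a neighbourhood (cf. [KL, §8.4]). So the torsor reduces to $J$ there.

Cover the compact path $\{\eta_r:0\le r\le R\}$ by finitely many small open sets $\Delta^\circ\subset\mathbf A^1$, each meeting the path. Take each $\Delta^\circ$ to be the complement in $\mathbf P^1$ of finitely many disjoint closed discs defined over $\overline K$. Let $\Delta\subset\mathbf A^1$ be the affinoid complement of the corresponding open discs.

Choose a small neighbourhood $W'$ of $\phi$ in $W$ that is the preimage of a Laurent domain $W'_{m_1}\subset W_{m_1}$. We may arrange that:

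- each $\Delta\times W'$ lies in $\mathcal D$, and the torsor reduces over it to a compact open subgroup;
- $d(\theta\phi')\ge s$ for all $\phi'\in W'$.

For each $\Delta$, pull the reduced torsor back to the cover obtained by extracting all $p$-power roots of $z-z_0$, for some $z_0\notin\Delta$. Call the result $\mathcal T_\infty$. It is affinoid perfectoid, and it is an inverse limit of smooth affinoids $\mathcal T_i$ that are finite étale over $\Delta\times W'_{m_1}$. The functions on the $\mathcal T_i$ are dense in $\mathcal O(\mathcal T_\infty)$ [Sch, §4]. Each $\mathcal T_i$ has dimension $N-s+1$ and descends to a finite extension of $K$. We have a map $\Phi:\mathcal T_\infty\to\mathfrak A$.

**Step 2: good points.** Call $z\in\Delta^\circ(\overline K)$ *good* if, for every $m$ and almost all $j$, there is $x\in\mathcal T_\infty(C)$ over $z$ such that $\Phi(x)$ is an $(n_j,m)$-weight of $Q^j$.

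Two reductions of the torsor over the compact set $\{z\}\times W'$ differ by elements of a compact subset of $G$. By (∗), goodness therefore does not depend on the chart. In the same way, the canonical trivialization and the points $\phi^j$ show that $z=0$ is good.

**Step 3: if one point of $\Delta^\circ(\overline K)$ is good, then all are.** Let $z_1\in\Delta^\circ(\overline K)$. Consider the tree spanned by $z_1$ and the boundary points of $\Delta^\circ$; these points are its leaves. The Green function with pole $z_1$ has positive rational slopes at the boundary points. So there is a rational function $f$ whose only zero is $z_1$, with one pole in each removed open disc, such that $\Delta=\{|f|\le1\}$. In particular, $f:\Delta\to\mathbf B^1$ is finite.

By (3.2) and Propositions 4.4(b) and 4.6(a), the set $\Phi^{-1}(Y)$ lies over $\Delta\times(Z\cap W')$. By Proposition 4.6(c), all points of $Z\cap W'$ have the same residue field as $C$. So this compact set maps into the interior $\operatorname{Int}(W'_{m_1}/C)$. Choose a compact neighbourhood $\mathcal C$ of its image inside that interior. By (∗∗), for $m$ large and almost all $j$, every $x$ for which $\Phi(x)$ is an $(n_j,m)$-weight lies over $\Delta\times\mathcal C$.

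Fix such an $m$, large enough for Lemma 4.3 applied to the compact set $\Phi(\mathcal T_\infty)$. Approximate the coordinates $\Phi_m$ to within $|p|$ by functions $\Psi$ on some $\mathcal T_i$, defined over a finite extension of $K$. Choose $r$ with $|\Psi-1|\le|r|$ and $|p|\le|r|<1$. These choices are independent of $j$.

For almost all $j$, apply Lemma 2.4 to $D_r(H_{n_j-m})\otimes Q^j$, with radius $p/r$ and the maps $(\Psi-1)/r$ and $f$ on $\mathcal T_i$. We check its hypotheses.

- Condition (i) holds by Lemma 4.3.
- Condition (ii) holds because $f$ and $\mathcal T_i\to\Delta\times W'_{m_1}$ are finite, so the preimage of $\Delta\times\mathcal C$ lies in $\operatorname{Int}(\mathcal T_i/\mathbf B^1)$.
- The set $\Sigma$ is nonempty, because some point is good and $\mathcal T_i(\overline K)$ is dense in $\mathcal T_i(C)$.

The lemma gives a point of $\Sigma$ over $z_1$, which we lift to $\mathcal T_\infty(C)$. So $z_1$ is good.

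**Step 4: conclusion.** The path is connected, so all $\overline K$-points of all the $\Delta^\circ$ are good. Letting $j$ and $m$ grow and using compactness, we see that $\Phi^{-1}(Y)$ has a point over each good $z$. Good points are dense in $\Delta^\circ$, so $\Phi^{-1}(Y)$ also has a point over $\eta_R$.

The image of $\Phi^{-1}(Y)$ in $\mathcal D$ is closed, because $Y$ is closed and $G$-stable. We have shown that it meets $\{\eta_R\}\times W'$ for every sufficiently small $W'$. So it contains $(\eta_R,\phi)$. This proves (5.2). ∎

## 6. Finite length

Choose a finite extension $E'/\mathbf Q_p$ that splits $\mathbf G$ and contains all conjugates of $E$. Then $E'\otimes M^{\rm an}$ is a finite sum of modules with infinitesimal characters. Enlarge $E'$ so that each of these characters comes from an $E'$-rational weight $\lambda$ with $\lambda+\rho$ dominant, where $\rho$ is now the half-sum of positive roots.

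Let $\mathfrak l\subset\mathfrak g_{E'}$ be a Chevalley lattice. We may assume that $\mathfrak h\subset p^2\mathfrak l$. Let $\mathcal U_n$ be the affinoid enveloping algebra of $p^n\mathfrak l$, and put
$$\mathcal F_n(Q)=\mathcal U_n\otimes_{D(H_n)}Q .$$

We use affinoid Beilinson–Bernstein localization. It is proved in [AW, §6] and extended to all $p$ in [Ard, §5.3]; see also [Sta, Thm. 5.7]. For $\lambda+\rho$ dominant and $n$ large, the completed sheaf $\widehat{\mathcal D}^\lambda_n$ of twisted differential operators on the flag variety has as global sections the corresponding central quotient of $\mathcal U_n$. Moreover, global sections are exact on coherent modules. So every finitely generated module with that central character is the module of global sections of its localization.

On each Weyl translate of the big cell, the sections of $\widehat{\mathcal D}^\lambda_n$ form the Tate–Weyl algebra in variables $q_1,\dots,q_d,\ p^n\partial_1,\dots,p^n\partial_d$.

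**Proposition 6.1.** *For all large $n$, the $\mathcal U_n$-module $\mathcal F_n(M^{\rm an})$ has finite length.*

*Proof.* Fix one summand and one translate of the big cell. Let $\mathcal L_n$ be the sections of the localization there, with scalars extended to a large field $K_0$ with completed algebraic closure $C_0$. We claim that $\dim\mathcal L_n\le d$ for large $n$.

Suppose not. Along a sequence $n_j\to\infty$, the same $d+1$ variables are algebraically independent on the support of $\overline{\mathcal L}_{n_j}$. Adjoin generic elements $\tau_1,\dots,\tau_{d+1}$ to $K_0$ as in §4. Lemma 2.2(b) gives $\delta_j$-points $a_j$ of $\mathcal L_{n_j}$, with $\delta_j\to0$, at which these variables equal the $\tau_i$.

Regard $a_j$ as a point of the cotangent bundle of the flag variety, and let $\mu$ be the moment map. The Lie algebra acts by first-order operators with principal symbol $\mu$. So on $\mathcal L_{n_j}(a_j,\delta_j)$, the element $p^{n_j}e_i$ acts within $o(1)$ of $\mu(a_j)(e_i)$. This module is nonzero and is generated by the image of $M^{\rm an}$. Hence Lemma 4.2 applies to $\exp\mu(a_j)$, with $m_0=0$. It gives $\phi^j$ with $\theta\phi^j=\mu(a_j)$.

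Let $(\phi,a)$ be a geometric point above the limit of $(\phi^j,a_j)$. By Proposition 4.4, $\phi$ is nilpotent. By Proposition 3.1, it is defined over a field $C_1$ with $\operatorname{ab}(C_1/C_0)\le d(\theta\phi)$. The point $a$ lies in the Springer fibre over $\theta\phi$, which has dimension $d-d(\theta\phi)$ [CG, §3.3]. So $\operatorname{ab}(C_1(a)/C_0)\le d$. But $C_1(a)$ contains $\tau_1,\dots,\tau_{d+1}$. This contradiction proves the claim.

By Lemma 2.3, every nonzero subquotient of $\mathcal L_n$ has dimension exactly $d$. So the length of $\mathcal L_n$ is at most its multiplicity. Thus the localization has finite length, and by exactness so does its module of global sections. ∎

**Proof of Theorem A.** Take $n_0\ge2$ as in Theorem 5.1. The algebra $\widehat U_l=A_l(1,p^2)$ is the affinoid enveloping algebra of $p^{l-2}\mathfrak h$. By Lemma 2.2, the maps $\widehat U_{l+1}\to\widehat U_l$ are flat for $l\ge2$. Choose $n\ge n_0$ so large that Proposition 6.1 holds and $\mathcal U_n$ maps to $\widehat U_{n_0}$.

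The functor
$$Q\longmapsto\widehat U_{n_0}\otimes_{\mathcal U_n}\mathcal F_n(Q)=\widehat U_{n_0}\otimes_{D(H_n)}Q$$
is exact, and its value on $Q$ surjects onto $Q_{(n_0)}$. By Theorem 5.1, it kills no nonzero $G$-stable coadmissible subquotient of $M^{\rm an}$.

Now let $M^{\rm an}=N_0\supsetneq N_1\supsetneq\dots\supsetneq N_b=0$ be a chain of $G$-stable coadmissible submodules. Each map
$$\mathcal F_n(M^{\rm an}/N_{i+1})\to\mathcal F_n(M^{\rm an}/N_i)$$
is surjective. None is an isomorphism, by the preceding paragraph. So $b$ is at most the length of $\mathcal F_n(M^{\rm an})$, which is finite by Proposition 6.1. ∎

## References

- [Ard] K. Ardakov, *Equivariant 𝒟-modules on rigid analytic spaces*, Astérisque 423 (2021).
- [AW] K. Ardakov, S. Wadsley, *On irreducible representations of compact p-adic analytic groups*, Ann. of Math. 178 (2013).
- [Ber] V. Berkovich, *Spectral theory and analytic geometry over non-Archimedean fields*, AMS, 1990.
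- [CG] N. Chriss, V. Ginzburg, *Representation theory and complex geometry*, Birkhäuser, 1997.
- [Col] P. Colmez, *Espaces de Banach de dimension finie*, J. Inst. Math. Jussieu 1 (2002).
- [Din] P. Ding, *Finite length of locally analytic vectors for GL₂(F) and $D_F^\times$*, arXiv:2610.15841.
- [DLLM] A. Dotto, D. Le, B. V. Le Hung, S. Morra, *A note on finite length for GL₂*, arXiv:2611.20896.
- [DPS1] G. Dospinescu, V. Paškūnas, B. Schraen, *Infinitesimal characters in arithmetic families*, Selecta Math. 31 (2025); arXiv:2012.01041.
- [DPS2] G. Dospinescu, V. Paškūnas, B. Schraen, *Gelfand–Kirillov dimension and the p-adic Jacquet–Langlands correspondence*, J. reine angew. Math. 801 (2023).
- [FF] L. Fargues, J.-M. Fontaine, *Courbes et fibrés vectoriels en théorie de Hodge p-adique*, Astérisque 406 (2018).
- [Fon] H. L. Fong, *Higgs bundles on the Fargues–Fontaine curve*, arXiv:2606.06092.
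- [FS] L. Fargues, P. Scholze, *Geometrization of the local Langlands correspondence*, arXiv:2102.13459.
- [Gin] V. Ginzburg, *The global nilpotent variety is Lagrangian*, Duke Math. J. 109 (2001).
- [KL] K. Kedlaya, R. Liu, *Relative p-adic Hodge theory: foundations*, Astérisque 371 (2015).
- [Lan] E. Landvogt, *Some functorial properties of the Bruhat–Tits building*, J. reine angew. Math. 518 (2000).
- [LvO] H. Li, F. van Oystaeyen, *Zariskian filtrations*, Kluwer, 1996.
- [Poi] J. Poineau, *Les espaces de Berkovich sont angéliques*, Bull. Soc. Math. France 141 (2013).
- [Sch] P. Scholze, *p-adic Hodge theory for rigid-analytic varieties*, Forum Math. Pi 1 (2013).
- [Sor] R. Sorgdrager, *Gelfand–Kirillov bound for p-adic Banach representations with infinitesimal character for GL₂ and quaternion units*, arXiv:2602.08856.
- [ST] P. Schneider, J. Teitelbaum, *Algebras of p-adic distributions and admissible representations*, Invent. Math. 153 (2003).
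- [Sta] I. Stanciu, *Primitive ideals in the affinoid enveloping algebras of semisimple Lie algebras*, arXiv:2103.16906.
- [Tat] J. Tate, *p-divisible groups*, Proc. Conf. Local Fields (Driebergen), Springer, 1967.
- [Zha] J. Zhao, with an appendix by Y. Hu, *Ramified tori and Gelfand–Kirillov dimension of mod p representations*, arXiv:2611.04350.
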